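\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Soliton resolution for generic NLS with radial data]
{Soliton resolution for generic nonlinear Schr\"odinger equations with radial data in dimensions three, four, and five}
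\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the equation $iu_t+\Delta u=Vu+f(|u|^2)u$ with spherically symmetric data in dimensions $d=3,4,5$, for a Baire-generic choice of the smooth potential $V$ and the smooth nonlinearity $f$. Every radial solution that stays bounded in $H^1_x$ is asymptotic in $\dot H^1_x$ to the sum of a free wave and a single soliton. There is no smallness condition and no spectral hypothesis. The main step is a Liouville theorem: for a generic equation, the only radial solutions that do not radiate are standing waves.
\end{abstract}

\maketitle

\section{Introduction}

We study the nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u=G(u)\quad\text{with}\quad G(u):=V(x)u+f(|u|^2)u
\end{equation}
on $\R\times\R^d$, where $d\in\{3,4,5\}$, the functions $V$ and $f$ are real, and $V$ is radial. The conserved mass and energy are
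$$
M(u):=\int_{\R^d}|u|^2\,dx,\qquad
E(u):=\frac12\int_{\R^d}\Bigl(|\nabla u|^2+V|u|^2+\int_0^{|u|^2}f(\rho)\,d\rho\Bigr)dx.
$$

The choice $V=0$, $f(\rho)=-\rho^{2/d}$ gives the focusing mass-critical equation. Killip, Visan, and Zhang \cite{KVZ} showed that its radial solutions scatter when their mass is below that of the ground state. Such a restriction is unavoidable, because solitons do not scatter. This paper concerns the question behind results of this kind: are solitons the \emph{only} obstruction to scattering for bounded solutions of any size? We first specify the equations to be considered.

\begin{definition}[The space of equations]\label{D:X}
Fix $\alpha>\frac1{d-1}$ and $0<\beta<\frac2{d-2}$. Let $\mu(\rho)=\rho^\alpha$ for $\rho\le1$ and $\mu(\rho)=\rho^\beta$ for $\rho\geq1$. Let $\mathcal F$ be the space of real $f\in C^\infty(0,\infty)$ such that
$$
|f(\rho)|+\rho|f'(\rho)|=o(\mu(\rho))\quad\text{as $\rho\to0$ and as $\rho\to\infty$}.
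$$
Its topology is given by the norm $\|f\|:=\sup(|f|+\rho|f'|)/\mu$ together with the seminorms of $C^\infty_{\rm loc}(0,\infty)$. We write $\X$ for the Fr\'echet space of pairs $(V,f)$ with $V$ a real radial Schwartz function and $f\in\mathcal F$.
\end{definition}

The condition on $\alpha$ makes the nonlinearity short-range on radial functions, and the condition on $\beta$ makes it energy-subcritical. Any sum of powers $\pm|u|^pu$ with $\frac2{d-1}<p<\frac4{d-2}$ is included for suitable $\alpha$ and $\beta$. This covers the mass-critical power, as well as the cubic power on $\R^3$.

For $(V,f)\in\X$, each $u_0\in H^1_x$ gives rise to a unique maximal solution in $C^0_tH^1_x$. It conserves mass and energy, and it continues for as long as its $H^1_x$ norm is bounded; see \cite[Chapter 4]{Caz}.

\begin{definition}[Soliton]
A \emph{soliton} is a real radial $Q\in H^1_x(\R^d)$ such that $e^{i\omega t}Q$ solves \eqref{nls} for some $\omega\in\R$. We allow $Q=0$.
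\end{definition}

Radial symmetry leaves room for just one soliton, so the soliton resolution conjecture takes the following form.

\begin{conjecture}[Soliton resolution]\label{conj}
Every radial solution to \eqref{nls} that is bounded in $H^1_x$ on $[0,\infty)$ is asymptotic to the sum of a free wave and a soliton with a time-dependent phase.
\end{conjecture}

Our main result is that this holds for generic equations.

\begin{theorem}\label{main}
Let $d\in\{3,4,5\}$. For all $(V,f)$ in a dense $G_\delta$ subset of $\X$, the following is true. If $u$ is a radial solution to \eqref{nls} on $[0,\infty)$ with $\sup_{t\ge0}\|u(t)\|_{H^1_x}<\infty$, then there are $u_+\in H^1_x$, a soliton $Q$, and a real function $\gamma(t)$ such that
\begin{equation}\label{resolution}
\lim_{t\to\infty}\bigl\|u(t)-e^{it\Delta}u_+-e^{i\gamma(t)}Q\bigr\|_{\dot H^1_x}=0.
\end{equation}
If $d=5$ and $\alpha>\frac25$, then \eqref{resolution} holds in $H^1_x$.
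\end{theorem}

When $\beta\le2/d$, the conservation laws and the Gagliardo--Nirenberg inequality bound every solution in $H^1_x$. We therefore have

\begin{corollary}[Resolution for all data]
If $\beta\le 2/d$, then for generic $(V,f)\in\X$ every radial $u_0\in H^1_x$ leads to a global solution obeying \eqref{resolution}.
\end{corollary}

\begin{remarks}
1. Only the equation is generic; the data are arbitrary. The limit $Q$ may be an excited state and it may be unstable.

2. By Sobolev embedding and interpolation, \eqref{resolution} also holds in $L^q_x$ for $2<q\le\frac{2d}{d-2}$. Outside the last case of the theorem, we do not claim convergence in $L^2_x$.

3. The theorem does not decide Conjecture~\ref{conj} for any prescribed equation. The pure power equations with $V=0$ are limits in $\X$ of equations to which it applies, but we do not prove the conjecture for them. Our argument perturbs both $V$ and $f$.
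\end{remarks}

For the mass-critical equation, scattering below the ground state was proved for radial data in \cite{KTV,KVZ} and in general by Dodson \cite{Dod}. Blowup slightly above that mass is described by Merle and Rapha\"el \cite{MR}. At arbitrary mass, Kwak and Kwon \cite{KwK} have recently obtained lower bounds on the blowup rate.

The closest predecessors of Theorem~\ref{main} are due to Tao \cite{T1,T2,T3}. He treated the radial cubic equation on $\R^3$ and intercritical equations in dimensions $d\geq5$, and showed that a bounded solution is a free wave plus a remainder that is compact in a suitable sense. Liu and Soffer \cite{LS} obtained a decomposition into free and weakly localized parts for very general radial interactions. These results leave open whether the remainder is a soliton. It could in principle be a breather, a quasi-periodic or chaotic solution, or a chain of orbits connecting solitons.

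For small data, the remainder has been identified under spectral and Fermi golden rule hypotheses \cite{CM,SW,TY}. For large data, resolution theorems have relied on special structure. Examples are complete integrability \cite{BJM}, self-duality \cite{KKO}, the energy-critical wave equation \cite{DKM,JL}, and nonlinearities concentrated at a point \cite{KK}. Komech has conjectured that attraction to solitons holds for generic $U(1)$-invariant equations \cite{Kom}; Theorem~\ref{main} confirms this for radial solutions in the class $\X$. The idea that a perturbation destroys a given periodic or quasi-periodic solution by making it radiate appears in the work of Sigal \cite{Sig}. The difficulty here is to destroy all such solutions at once, knowing nothing about their time dependence or their linearization.

\subsection{Outline of the proof}
As in \cite{KTV,KVZ}, we reduce to solutions that have no scattered wave and show that they enjoy additional regularity. Those papers conclude using the energy and a virial identity, which are coercive only below the ground state. It is this last step that we replace.

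\begin{definition}[Non-radiating solution]
A bounded weakly continuous function $w:\R\to L^2_x$ is \emph{non-radiating} if $e^{-it\Delta}w(t)\rightharpoonup0$ as $t\to\pm\infty$. A \emph{non-radiating solution} is a radial non-radiating $U\in L^\infty_tH^1_x(\R\times\R^d)$ that solves \eqref{nls} in the sense of distributions.
\end{definition}

The first step follows the ideas of \cite{T1,T2,T3}. We prove it in Section~\ref{S:red}, since our class of equations is different.

\begin{theorem}[Reduction to non-radiating solutions]\label{T:red}
Let $(V,f)\in\X$ and let $u$ be a radial solution bounded in $H^1_x$ on $[0,\infty)$. There is $u_+\in H^1_x$ such that every sequence $t_n\to\infty$ has a subsequence along which
$$
u(t_n)-e^{it_n\Delta}u_+\to U(0)\quad\text{in }\dot H^1_x,
$$
where $U$ is a non-radiating solution with $E(U(0))=E(u)-\frac12\|\nabla u_+\|_2^2$. If $d=5$ and $\alpha>\frac25$, the convergence holds in $H^1_x$.
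\end{theorem}

The heart of the paper is the next result, proved in Sections~\ref{S:reg} and~\ref{S:death}.

\begin{theorem}[Liouville theorem]\label{T:rigid}
For $(V,f)$ in a dense $G_\delta$ subset of $\X$, every non-radiating solution has the form $e^{i\theta+i\omega t}Q$ with $Q$ a soliton.
\end{theorem}

The mechanism is as follows. Suppose that $\rho=|U|^2$ varies in time at some radius $r_0$. We give a high derivative of $V$ a small jump at $r_0$, and we add a ripple $\lambda^{-n}\cos(\lambda\rho)$ to $f$. Together these act as a source on the sphere $|x|=r_0$ that oscillates in time at frequency $\lambda\rho_t$. This source emits a wave whose size we can compute. A non-radiating solution is too smooth in time for the rest of the nonlinearity to cancel that wave, so we reach a contradiction. Compactness and Baire's theorem transfer the conclusion to generic smooth equations.

It remains possible that $u$ drifts slowly along a continuum of solitons. This is excluded in Section~\ref{S:drift} by a transversality argument.

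\begin{theorem}[Absence of drift]\label{T:drift}
For $(V,f)$ in a dense $G_\delta$ subset of $\X$, the following holds. Let $\Omega\subset H^1_x$ be compact and connected in the weak topology. If all its elements are of the form $e^{i\theta}Q$ with $Q$ a soliton, and all have the same energy, then $\Omega$ lies in a single circle $\{e^{i\theta}Q:\theta\in\R\}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $(V,f)$ in the intersection of the two $G_\delta$ sets. The set $\Omega$ of weak limit points of $u(t)$ as $t\to\infty$ is weakly compact and connected. Since $e^{it\Delta}u_+\rightharpoonup0$, Theorems~\ref{T:red} and~\ref{T:rigid} show that Theorem~\ref{T:drift} applies to $\Omega$. So $\Omega$ lies in one circle, and the strong convergence in Theorem~\ref{T:red} gives the claim.
\end{proof}

\section{Notation and linear estimates}

\subsection{Some notation}
We write radial functions in terms of $r=|x|$, and $P_N$ denotes the usual Littlewood--Paley projections. We call $(V,f)$ \emph{admissible} if $f\in\mathcal F$ and $V$ is real, radial, and continuous with $\|V\|:=\sup\langle x\rangle^2|V|<\infty$. Admissible pairs are normed by $\|V\|+\|f\|$. Implicit constants may depend on upper bounds for this norm and for the $H^1_x$ norms of the solutions involved. Note that pairs with $V\in C_c^\infty(\R^d)$ and $f\in C_c^\infty(0,\infty)$ are dense in $\X$.

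Let $\sigma=\min\{2,(d-1)\alpha\}>1$ and fix $b$ and $s$ with
$$
\max\{(d-2)\beta,\tfrac74\}<b<2,\qquad b-1<s<1.
$$
Then $\frac d2-s<b$, and $H^s_x\subset L^q_x$ with $q:=\frac{2d}{d-2s}>\frac d2$. Put $\Theta(x)=|x|^{-b}$ for $|x|\le1$ and $\Theta(x)=|x|^{-\sigma}$ for $|x|\geq1$.

Radial functions obey the Sobolev inequalities (see \cite{CO})
\begin{equation}\label{radial}
|u(x)|\lesssim|x|^{-\frac{d-1}2}\|u\|_{H^1_x},\qquad |u(x)|\lesssim|x|^{s'-\frac d2}\|u\|_{H^{s'}_x}\quad(\tfrac12<s'\le1).
\end{equation}
Hence for radial $u,v$ in a bounded subset of $H^1_x$,
\begin{equation}\label{lip}
|G(u)-G(v)|\lesssim\Theta|u-v|.
\end{equation}
By Hardy's inequality, $G(u)$ is then bounded in $H^{-1}_x$. Moreover, the integral of $\Theta|u|^2$ is uniformly small near $0$ and near $\infty$. So $\int G(u)\bar u$ and the potential terms of $E(u)$ converge whenever $u$ converges weakly in $H^1_x$ and $(V,f)$ converges in norm.

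For functions of spacetime we define
$$
\|g\|_Y:=\sum_{r\in2^{\mathbb Z}}r\,\|g\|_{L^\infty_tL^2_x(r/2\le|x|\le2r)}.
$$
As $1-b+s>0$ and $\sigma>1$, Hardy's inequality gives
\begin{equation}\label{hardy}
\|\Theta w\|_Y\lesssim\|w\|_{L^\infty_tH^s_x}.
\end{equation}
If $\hat\varphi\in C_c^\infty(\R^d\setminus\{0\})$, then $e^{it\Delta}\varphi$ decays rapidly in $t$ on a region $|x|\le c|t|$. Therefore
\begin{equation}\label{cook}
\int_{\R^d}\Theta\,|w|\,|e^{it\Delta}\varphi|\,dx\lesssim_\varphi\langle t\rangle^{-\sigma}\|w\|_{H^s_x}.
\end{equation}

\subsection{An in/out decomposition}
Following \cite{KTV,KVZ,T1}, we will estimate incoming waves from the past and outgoing waves from the future. It is convenient to define them through the translation representation of Lax and Phillips \cite{LP}.

\begin{lemma}[Propagation estimate]\label{L:inout}
There are bounded operators $\Pi^\pm$ on $L^2_x$ with $\Pi^++\Pi^-=1$ such that $\Pi^\mp e^{\pm it\Delta}\to0$ strongly as $t\to\infty$ and
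\begin{equation}\label{inout}
\int_0^\infty\bigl\|\Pi^\mp e^{\pm it\Delta}\psi(-i\nabla/N)1_{|x|\le r}\bigr\|_{L^2\to L^2}\,dt\lesssim_\psi\frac rN
\end{equation}
for all $N,r>0$ and $\psi\in C_c^\infty(\R^d\setminus\{0\})$.
\end{lemma}

\begin{proof}
For a suitable constant $c$, the formula
$$
Jg(y,\theta):=c\int_0^\infty e^{i\tau y}\,\hat g(\sqrt\tau\,\theta)\,\tau^{\frac{d-2}4}\,d\tau
$$
defines an isometry from $L^2(\R^d)$ into $L^2(\R\times S^{d-1})$. It satisfies $Je^{it\Delta}g(y)=Jg(y-t)$. Let $\Pi^\pm=J^*1_{\pm y>0}J$. Then $\|\Pi^\mp e^{\pm it\Delta}g\|_2\le\|Jg\|_{L^2(|y|>t)}$, which tends to zero.

Now let $g$ be supported in $|x|\le r$. We estimate $y^2J\psi(-i\nabla/N)g$ by Plancherel, using $\partial_\tau=(2|\xi|)^{-1}\partial_{|\xi|}$. If $Nr\geq1$, then $\|\nabla^j\hat g\|_2\lesssim r^j\|g\|_2$ shows that the integrand in \eqref{inout} is $O(\langle Nt/r\rangle^{-2})$. If $Nr\le1$, then $\|\nabla^j\hat g\|_\infty\lesssim r^{d/2}N^{-j}\|g\|_2$ shows that it is $O((Nr)^{d/2}\langle N^2t\rangle^{-2})$. Both bounds have integral $O(r/N)$.
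\end{proof}

\begin{corollary}[Smoothing]\label{C:smooth}
Suppose $w\in L^\infty_tH^s_x$ is non-radiating and $(i\partial_t+\Delta)w=g$ with $|g|\le C\Theta|w|+|g_1|$. Then
$$
\|w\|_{L^\infty_tH^s_x}\lesssim_C\|w\|_{L^\infty_tH^{-2}_x}+\|g_1\|_Y.
$$
\end{corollary}

\begin{proof}
Apply $\Pi^\pm P_N$ to Duhamel's formula based at time $T$, and let $T\to\pm\infty$. The linear term tends weakly to zero, so \eqref{inout} gives $\|P_Nw\|_{L^\infty_tL^2_x}\lesssim N^{-1}\|g\|_Y$. By \eqref{hardy}, for any $N_0\ge1$,
$$
\|w\|_{L^\infty_tH^s_x}\lesssim_C N_0^{s+2}\|w\|_{L^\infty_tH^{-2}_x}+N_0^{s-1}\bigl(\|w\|_{L^\infty_tH^s_x}+\|g_1\|_Y\bigr).
$$
Now take $N_0$ large.
\end{proof}

\section{Reduction to non-radiating solutions}\label{S:red}

\begin{proof}[Proof of Theorem~\ref{T:red}]
Let $\varphi$ be as in \eqref{cook}. The time derivative of $\langle u(t),e^{it\Delta}\varphi\rangle$ is integrable, so $e^{-it\Delta}u(t)$ has a weak limit $u_+\in H^1_x$. Put $v(t)=u(t)-e^{it\Delta}u_+$.

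As $u_t$ is bounded in $H^{-1}_x$, we may pass to a subsequence such that $u(t_n+t)\rightharpoonup U(t)$ in $H^1_x$ for every $t\in\R$. The limit is weakly continuous, and it solves \eqref{nls} by \eqref{lip} and Rellich's theorem. Also $v(t_n+t)\rightharpoonup U(t)$.

Consider the function $t\mapsto\langle v(t_n+t),e^{it\Delta}\varphi\rangle$. Its derivative is $O(\langle t\rangle^{-\sigma})$, it vanishes as $t\to\infty$, and its value at $t=-t_n$ tends to zero as $n\to\infty$. Hence
\begin{equation}\label{quant}
|\langle U(t),e^{it\Delta}\varphi\rangle|\lesssim_\varphi\langle t\rangle^{1-\sigma},
\end{equation}
and so $U$ is non-radiating.

To prove strong convergence, we use Duhamel's formula in the form
\begin{align*}
P_Nv(t)=\Pi^-e^{it\Delta}P_Nv(0)&-i\int_0^t\Pi^-e^{i\tau\Delta}P_NG(u(t-\tau))\,d\tau\\
&+i\int_0^\infty\Pi^+e^{-i\tau\Delta}P_NG(u(t+\tau))\,d\tau .
\end{align*}
Split $G(u)=\sum_rG_r$ by a smooth dyadic partition of unity in $x$. For each $r$ and $\tau$, the sequence $G_r(t_n\pm\tau)$ converges in $L^2_x$. By Lemma~\ref{L:inout}, \eqref{hardy}, and dominated convergence, $P_Nv(t_n)$ converges in $L^2_x$ for every $N$. Its limit must be $P_NU(0)$.

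Next, $|\nabla G(u)|\lesssim\Theta(|u|+|\nabla u|)$. By Hardy's inequality,
$$
\|G_r\|_{L^\infty_tL^2_x}\lesssim\min\{r,1\}\Theta(r),\qquad\|\nabla G_r\|_{L^\infty_tL^2_x}\lesssim\Theta(r).
$$
For $N\ge1$, we apply \eqref{inout} to $G_r$ when $Nr\le1$ and to $\nabla G_r$ otherwise. This gives
$$
\|P_Nv(t)\|_2\lesssim\|P_Nv(0)\|_2+\sum_{r\le1/N}\frac{r^{2-b}}N+\sum_{r>1/N}\frac{r\Theta(r)}{N^2}\lesssim\|P_Nv(0)\|_2+N^{b-3}.
$$
Since $b<2$, the high frequencies of $v(t)$ are uniformly small in $H^1_x$. The low frequencies are uniformly small in $\dot H^1_x$ because the mass is bounded. Thus $v(t_n)\to U(0)$ in $\dot H^1_x$. In particular $\|\nabla u(t_n)\|_2^2\to\|\nabla u_+\|_2^2+\|\nabla U(0)\|_2^2$, and the energy identity follows.

Finally, let $d=5$ and $\alpha>\frac25$. We use the double Duhamel argument, as in \cite{T2}. Put $a=\min\{\alpha,\frac12\}$ and $p=\frac2{1+2a}$. Then $G(u)\in L^\infty_tL^p_x$, because $(1+2\beta)p<\frac{10}3$. Represent one factor in $\|P_{\le N}v(t)\|_2^2$ from time $0$ and the other from time $+\infty$. The dispersive and Bernstein estimates yield
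$$
\|P_{\le N}v(t)\|_2^2\lesssim|\langle P_{\le N}^2v(t),e^{it\Delta}v(0)\rangle|+\int_t^\infty\!\!\int_0^t\min\Bigl\{N^2,\frac1{t''-t'}\Bigr\}^{5a}dt'\,dt''.
$$
The first term vanishes as $t\to\infty$ and the second is $O(N^{10a-4})$. As $10a>4$, we obtain convergence in $L^2_x$ too.
\end{proof}

\section{Additional regularity}\label{S:reg}

In this section $(V,f)$ is admissible and $U$ is a non-radiating solution with $\|U\|_{L^\infty_tH^1_x}\le A$. We write $D_hw=h^{-1}(w(t+h)-w(t))$. If $w$ is non-radiating, then so is $D_hw$.

\begin{proposition}[Basic regularity]\label{P:basic}
We have $U_t\in L^\infty_tH^s_x$, and $U(t)$ is bounded and H\"older continuous on $\R^d$. The functions $U$, $U_r$, and $U_t$ are H\"older continuous on compact subsets of $\R\times(0,\infty)$. All bounds depend only on $A$ and an upper bound for $\|V\|+\|f\|$.
\end{proposition}

\begin{proof}
The equation bounds $D_hU$ in $H^{-1}_x$. By \eqref{lip} and Corollary~\ref{C:smooth}, it is bounded in $L^\infty_tH^s_x$ uniformly in $h$. This proves the first claim.

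Now write $U=(1-\Delta)^{-1}[U+iU_t-G(U)]$. As $U+iU_t\in L^q_x$ with $q>d/2$, its contribution is bounded and H\"older continuous. Suppose $|U|\lesssim1+|x|^{-a}$ with $0<a\le\frac{d-2}2$. Then $|G(U)|\lesssim1+|x|^{-a-b}$, so the same bound holds with any $a'\geq0$ such that $a'>a+b-2$. Starting from \eqref{radial}, we find in finitely many steps that $U$ is bounded. Then $G(U)\in L^\infty_x+L^p_x$ for some $p>d/2$, and $U(t)$ is H\"older continuous.

Away from $r=0$, a radial $H^s_x$ function is $C^{s-1/2}$. So $U_t$ is H\"older in $r$ there, and the equation bounds $U_{rr}$. Moreover, $U$ is Lipschitz in $t$, and by the equation $U_t$ is Lipschitz in $t$ with values in $H^{-2}_{\rm loc}$. Interpolation gives the last claim.
\end{proof}

\begin{corollary}[Compactness]\label{C:compact}
Let $(V_n,f_n)\to(V,f)$ in norm, and let $U_n$ be non-radiating solutions for $(V_n,f_n)$ with $\|U_n\|_{L^\infty_tH^1_x}\le A$. Then a subsequence converges in $C^1_{\rm loc}(\R\times(0,\infty))$ to a non-radiating solution for $(V,f)$ obeying the same bound.
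\end{corollary}

\begin{proof}
The Arzel\`a--Ascoli theorem provides a limit, which solves the equation. By \eqref{cook}, the $U_n$ obey \eqref{quant} uniformly in $n$. So the limit is non-radiating.
\end{proof}

\begin{proposition}[Regularity in time]\label{P:time}
Let $n\geq1$. Suppose that $\supp V\subset\{|x|\le C\}$, $\supp f\subset[C^{-1},C]$, and $\|V\|_\infty+\|f\|_{C^n}\le C$. Then
$$
\|\partial_t^jU\|_{L^\infty_{t,x}}+\|\partial_t^{j+1}U\|_{L^\infty_tH^s_x}\lesssim_{A,C,n}1\quad\text{for }0\le j\le n-1.
$$
\end{proposition}

\begin{proof}
Put $w_j=\partial_t^jU$ and $F(z)=f(|z|^2)z$. By \eqref{radial}, $V$ and all derivatives $F^{(l)}(U)$ vanish outside a fixed ball $B$. The case $j=0$ is Proposition~\ref{P:basic}. Let $1\le j\le n-1$ and assume the claim for smaller indices. Then
$$
(i\partial_t+\Delta)w_j=g_j:=Vw_j+F'(U)w_j+R_j,
$$
where $R_j$ is a sum of terms $F^{(l)}(U)(w_{i_1},\dots,w_{i_l})$ with $2\le l\le j$ and all indices in $[1,j-1]$. In particular $R_j$ is bounded. The identity $w_j=i(\Delta w_{j-1}-g_{j-1})$ shows inductively that $w_j$ is non-radiating, since $g_{j-1}$ is bounded in $L^2_x$ and supported in $B$.

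The equation bounds $D_hw_j$ in $H^{-2}_x$, and
$$
|D_hg_j|\lesssim1_B\Bigl(|D_hw_j|+|D_hU|\,|w_j|+\sum_{i<j}|D_hw_i|\Bigr).
$$
By \eqref{radial}, $|D_hU|\lesssim|x|^{s-d/2}\lesssim\Theta$ on $B$. So by \eqref{hardy}, all terms on the right but the first are bounded in $Y$. Corollary~\ref{C:smooth} now bounds $D_hw_j$, and hence $w_{j+1}$, in $L^\infty_tH^s_x$. Finally, $w_j$ and $\Delta w_j=g_j-iw_{j+1}$ are bounded in $L^q_x$. As $q>d/2$, $w_j$ is bounded.
\end{proof}

\section{Death of a breather}\label{S:death}

In this section we prove Theorem~\ref{T:rigid}. Throughout, $\rho=|U|^2$.

\subsection{A countable family of enemies}
Let $A$ be a positive integer and let $r_0,\rho_0,\eta$ be positive rationals with $4\eta<\rho_0$. Let $\B=\B(A,r_0,\rho_0,\eta)$ be the set of admissible pairs that have a non-radiating solution $U$ with
\begin{gather}
\|U\|_{L^\infty_tH^1_x}\le A,\qquad|\rho(0,r_0)-\rho_0|\le\eta,\qquad A^{-1}\le|\rho_t(0,r_0)|\le A,\label{bad1}\\
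r>0\text{ and }|\rho(0,r)-\rho_0|<4\eta\quad\Longrightarrow\quad r\ge A^{-1}\text{ and }|\rho_r(0,r)|\ge A^{-1}.\label{bad2}
\end{gather}
By Corollary~\ref{C:compact}, $\B$ is norm-closed among admissible pairs.

\begin{lemma}\label{L:enemy}
If $(V,f)$ lies in none of the sets $\B$, then each of its non-radiating solutions has the form $e^{i\theta+i\omega t}Q$ with $Q$ a soliton.
\end{lemma}

\begin{proof}
Suppose the open set $\{\rho_t\ne0\}\subset\R\times(0,\infty)$ is not empty. If $\rho_r$ vanished on it, then for fixed $t$ and $c\neq0$ the set $\{r:\rho_t(t,r)=c\}$ would be open and closed. This contradicts the decay of $\rho_t$ as $r\to\infty$. So after a time translation, there is an interval $I$ on which neither $\rho_t(0,\cdot)$ nor $\rho_r(0,\cdot)$ vanishes.

By Sard's theorem, $\rho(0,I)$ contains a regular value $\rho_*>0$ of $\rho(0,\cdot)$ with $\rho_*\neq\rho(0,0)$. For small rational $\eta$, the set $\{r:|\rho(0,r)-\rho_*|\le5\eta\}$ is compact in $(0,\infty)$ and free of critical points. Choose rationals $\rho_0$ and $r_0\in I$ such that $\rho_0$ and $\rho(0,r_0)$ are within $\eta/2$ of $\rho_*$. Then \eqref{bad1} and \eqref{bad2} hold for large $A$, contrary to hypothesis.

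Thus $\rho_t\equiv0$; we may assume $\rho\not\equiv0$. By local mass conservation, $r^{d-1}\Im(\bar UU_r)$ is independent of $r$. Being integrable, it vanishes. So on each interval where $\rho>0$ we have $U=\sqrt{\rho(r)}\,e^{i\theta(t)}$, and the equation forces $\theta'$ to be a constant $\omega$.

Enlarge such an interval to a maximal open interval on which $U(t)=e^{i\omega t}U(0)$. There $U(0)$ is a nontrivial solution of a linear second order ODE. If $r_1\in(0,\infty)$ were an endpoint, then $U$ and $U_r$ could not both vanish at $r_1$. Hence $\rho>0$ just beyond $r_1$, and the frequency there equals $\omega$ by continuity of $U$ and $U_r$. This contradicts maximality, so $U(t)=e^{i\omega t}U(0)$ everywhere. The real and imaginary parts of $U(0)$ solve the same linear ODE and have zero Wronskian, so they are proportional.
\end{proof}

\subsection{The perturbation}
Fix $\B=\B(A,r_0,\rho_0,\eta)$, a positive integer $k\equiv2\pmod4$, and $\delta>0$. Let $f\in C_c^\infty(0,\infty)$ and
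\begin{equation}\label{kink}
V=V_0+\frac{\delta}{k!}\,\chi(r)\,(r-r_0)_+^k,
\end{equation}
where $V_0\in C_c^\infty(\R^d)$ is real and radial and $\chi\in C_c^\infty(r_0/2,2r_0)$ equals $1$ near $r_0$. Let $h$ be a smooth function that equals $1$ for $|\rho-\rho_0|\le2\eta$ and vanishes for $|\rho-\rho_0|\geq3\eta$. For a large parameter $N$, define
$$
n=2k+10,\qquad\eps=N^{-2n},\qquad\lambda_1=N^2,\qquad\lambda_2=\Bigl(5N+\frac1{r_0\sqrt A}\Bigr)^2,
$$
$$
g_N(\rho)=\eps\,h(\rho)\bigl[\cos(\lambda_1\rho)+\cos(\lambda_2\rho)\bigr].
$$
Then $g_N$ is bounded in $C^n$ and tends to zero in $C^{n-1}$.

\begin{proposition}[Forced radiation]\label{P:key}
For all sufficiently large $N$, we have $(V,f+g_N)\notin\B$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
By Lemma~\ref{L:enemy} and Baire's theorem, it suffices to show that each closed set $\B\cap\X$ has empty interior. Any non-empty open subset of $\X$ contains a compactly supported pair $(V_0,f)$. For some $k\equiv2\pmod 4$, it then contains all $(V_0+W,f+g)$ with $W$ and $g$ smooth, small in $C^{k-1}$, and supported in $[r_0/2,2r_0]$ and $\supp h$ respectively. Choose $\delta$ small and then $N$ large, so that $(V,f+g_N)\notin\B$. Since $\B$ is norm-closed, this remains true after a slight mollification of the last term in \eqref{kink}. The resulting pair lies in the given open set.
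\end{proof}

The rest of this section proves Proposition~\ref{P:key}. Suppose that for arbitrarily large $N$ there is a non-radiating solution $U$ for $(V,f+g_N)$ obeying \eqref{bad1} and \eqref{bad2}. Constants may depend on everything fixed above, but not on $N$ or $U$. We write
$$
G=VU+F(U)+S,\qquad F(z)=f(|z|^2)z,\qquad S=g_N(\rho)U.
$$
By \eqref{radial}, there is a fixed $R$ such that $V$, $f(\rho)$, and $h(\rho)$ vanish for $r\geq R-1$. Let $B=\{|x|<R\}$ and $I=[\frac1{2A},R]$. We write $[y]=y(r_0+)-y(r_0-)$ for the jump at $r_0$. Derivatives in $r$ are taken classically on each side of $r_0$.

\begin{lemma}\label{L:U}
The derivatives $\partial_t^jU$ with $j\le n-1$ are bounded on $\R\times\R^d$. The derivatives $\partial_r^i\partial_t^jU$ with $i+2j\le n-2$ are bounded on $\R\times I$, and have no jump if $i\le k+1$. Moreover,
\begin{equation}\label{jump}
[\partial_r^{k+2}\rho]=2\delta\rho(t,r_0).
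\end{equation}
There is a fixed $t_*>0$ such that if $|t|\le t_*$ and $\rho(t,r)\in\supp h$, then $r\geq1/A$ and $|\rho_r(t,r)|\geq1/(2A)$.
\end{lemma}

\begin{proof}
The first claim is Proposition~\ref{P:time}. The functions $w_j=\partial_t^jU$ obey
$$
\partial_r^2w_j=-\tfrac{d-1}r\partial_rw_j-iw_{j+1}+\partial_t^jG .
$$
As $V\in C^{k-1}$ is piecewise smooth, the second claim follows by induction on $i$. Now take $j=0$ and differentiate $k$ times. The only term on the right with a jump is $V^{(k)}U$, so $[\partial_r^{k+2}U]=\delta U$. This gives \eqref{jump}. The last claim follows from \eqref{bad2} and the bounds on $\rho_t$ and $\rho_{rt}$.
\end{proof}

\subsection{A test wave}
A source on the sphere $r=r_0$ emits both outward and inward. The inward wave returns from the origin and can cancel the outward one. We included two frequencies in $g_N$ so that this cannot happen for both.

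For $i=1,2$ put $\xi_i=(\lambda_i|\rho_t(0,r_0)|)^{1/2}\sim N$ and $x_i=\xi_ir_0-(d-1)\frac\pi4$. By \eqref{bad1},
$$
x_2-5x_1-(d-1)\pi=\bigl(|\rho_t(0,r_0)|/A\bigr)^{1/2}\in[A^{-1},1].
$$
So one of $x_1,x_2$ is at distance at least $1/(6A)$ from $\frac\pi2+\pi\mathbb Z$. We call it $x_0$, and we call the corresponding wave number $\xi_0$. Thus
\begin{equation}\label{cos}
|\cos x_0|\gtrsim1.
\end{equation}

Fix a real $\phi\in C_c^\infty(-1,1)$ with $\phi(0)=1$ and let $\kappa=N^{1/4}$. With $|\zeta|=1$ to be chosen later, define the free wave
$$
z_0(t,r)=\zeta\,r^{-\frac{d-1}2}\int_0^\infty e^{-it\xi^2}\sqrt{\xi r}\,J_{\frac{d-2}2}(\xi r)\,\phi\Bigl(\frac{\xi-\xi_0}\kappa\Bigr)\frac{d\xi}\kappa .
$$
By Plancherel, $\|z_0(t)\|_2\sim\kappa^{-1/2}$. Write the Bessel function as an average of plane waves and integrate by parts in $\xi$. For a large fixed $C_0$ this gives
\begin{equation}\label{z0 tail}
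|z_0(t,x)|\lesssim_lN^2(\kappa N|t|)^{-l}\quad\text{for $x\in B$, $|t|\geq C_0/N$, and all $l$.}
\end{equation}
For functions on $\R\times B$ we use the norm and the real pairing
$$
\|y\|_*=\int_\R\langle Nt\rangle^n\|y(t)\|_{L^2(B)}\,dt,\qquad\pair yz=\Re\int_\R\int_By\bar z\,dx\,dt .
$$
The preceding bounds give $\|z_0\|_*\lesssim N^{-1}\kappa^{-1/2}$.

Define the advanced solution operator on $\R\times B$ by
$$
\mathcal Ey(t)=i\int_t^\infty1_Be^{i(t-t')\Delta}1_B\,y(t')\,dt'.
$$
Its kernel has norm $O(\langle t-t'\rangle^{-d/2})$, which is integrable, and $(i\partial_t+\Delta)\mathcal Ey=y$ in $B$. Since $U$ is non-radiating and $G$ is supported in $B$, Duhamel's formula gives
\begin{equation}\label{norad}
\pair G{z_0}=0\qquad\text{and}\qquad\pair G{\mathcal Ey}=\pair Uy\quad\text{for }y\in L^1_tL^2_x(\R\times B).
\end{equation}

\begin{lemma}\label{L:E}
Let $T$ be the Fourier multiplier in time with symbol $p(\tau/N^2)$, where $p\in C_c^\infty(\R\setminus\{0\})$ is even. Then $\|\mathcal ETy\|_*\lesssim_pN^{-1}\|y\|_*$.
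\end{lemma}

\begin{proof}
It suffices to show that the convolution kernel of $\mathcal ET$ has operator norm $O(\langle Nt\rangle^{-l})$ for every $l$. Let $\psi\in C_c^\infty(0,\infty)$ equal $1$ near $\supp p\cap(0,\infty)$. By unitarity and non-stationary phase,
$$
\|1_Be^{it\Delta}\psi(-\Delta/N^2)1_B\|_{L^2\to L^2}\lesssim_l\langle Nt\rangle^{-l}.
$$
Convolution with the kernel of $T$ preserves this bound. Apart from the cutoffs $1_B$, the remaining part of $\mathcal ET$ multiplies $e^{ix\cdot\xi-it\tau}$ by
$$
\frac{p(\tau/N^2)\,\bigl(1-\psi(|\xi|^2/N^2)\bigr)}{\tau-|\xi|^2}.
$$
On the support of the numerator, the denominator has modulus $\gtrsim N^2$. So the kernel in time is $O(\langle N^2t\rangle^{-l})$, uniformly in $\xi$.
\end{proof}

We now correct $z_0$ to an approximate solution of the linearized equation. Split $U=U_{\rm lo}+U_{\rm hi}$, where $U_{\rm lo}$ is the smooth projection of $U$ to time frequencies $|\tau|\lesssim N^{3/2}$. By Lemma~\ref{L:U},
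\begin{equation}\label{hilo}
\|U_{\rm hi}\|_{L^\infty_{t,x}}\lesssim N^{-\frac32(n-1)}\qquad\text{and}\qquad\|\partial_t^lU_{\rm lo}\|_{L^\infty_{t,x}}\lesssim_lN^{\frac32l}\quad\text{for all }l.
\end{equation}
Let $L$ be the real-linear operator
$$
Ly=Vy+F'(U_{\rm lo})y=\bigl(V+f(|U_{\rm lo}|^2)\bigr)y+2f'(|U_{\rm lo}|^2)\Re(\overline{U_{\rm lo}}\,y)\,U_{\rm lo}.
$$
It is symmetric for our pairing.

Fix real even functions $p_0,\dots,p_{3n}\in C_c^\infty(\R\setminus\{0\})$, and let $T_j$ be the corresponding multipliers as in Lemma~\ref{L:E}. We choose them so that $T_0z_0=z_0$ and $p_j=1$ near $\supp p_{j-1}$. Define
$$
z_j=\mathcal ET_jLz_{j-1}\quad(1\le j\le3n),\qquad z=\sum_{j=0}^{3n-1}z_j.
$$
Each $z_j$ is radial and has time frequencies in $N^2\supp p_j$. By Lemma~\ref{L:E},
\begin{equation}\label{zj}
\|z_j\|_*\lesssim N^{-1-j}\kappa^{-1/2}.
\end{equation}
We will estimate $\pair Sz$ in two ways.

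\subsection{The upper bound}
The first estimate expresses the absence of radiation.

\begin{lemma}\label{L:upper}
$|\pair Sz|\lesssim N^{-3(n-1)}=\eps N^{-2k-7}$.
\end{lemma}

\begin{proof}
By Taylor's theorem,
$$
G=S+\bigl(VU_{\rm lo}+F(U_{\rm lo})\bigr)+LU_{\rm hi}+O(|U_{\rm hi}|^2).
$$
The function $F$ is smooth and independent of $N$. So by \eqref{hilo}, the part of $VU_{\rm lo}+F(U_{\rm lo})$ at time frequencies $\gtrsim N^2$ is $O(N^{-l})$ for every $l$. The same holds for the coefficients of $L$. The first fact gives
$$
\pair G{z_{j-1}}=\pair S{z_{j-1}}+\pair{U_{\rm hi}}{Lz_{j-1}}+O(N^{-3(n-1)}).
$$
The second gives $(1-T_j)Lz_{j-1}=O(N^{-l})$ in $L^1_tL^2_x$. As $T_jU_{\rm lo}=0$, it follows from \eqref{norad} that
$$
\pair{U_{\rm hi}}{Lz_{j-1}}=\pair U{T_jLz_{j-1}}+O(N^{-l})=\pair G{z_j}+O(N^{-l}).
$$
Summing over $1\le j\le3n$, we obtain
$$
0=\pair G{z_0}=\pair Sz+\pair G{z_{3n}}+O(N^{-3(n-1)}).
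$$
Since $G$ is bounded, \eqref{zj} completes the proof.
\end{proof}

\subsection{The lower bound}
To compute $\pair Sz$ directly, we need the regularity of $z$ in $r$. Put $m=2k+5$ and $Z=(N\kappa)^{-1/2}$.

\begin{lemma}\label{L:z}
For $0\le i\le m$ and all $j$,
$$
\|\partial_r^iz_j\|_{L^1_tL^\infty_r(\R\times I)}\lesssim N^{i-j}Z\qquad\text{and}\qquad\bigl\|[\partial_r^iz_j]\bigr\|_{L^1_t}\lesssim N^{i-k-2}Z.
$$
The jump vanishes if $i\le k+1$.
\end{lemma}

\begin{proof}
With $z_{-1}=0$, we have
\begin{equation}\label{z eq}
\partial_r^2z_j=-\tfrac{d-1}r\partial_rz_j-i\partial_tz_j+T_jLz_{j-1}.
\end{equation}
On $z_j$, the derivative $\partial_t$ acts as convolution in time with a kernel of $L^1$ norm $O(N^2)$. The cases $i=0,1$ therefore follow from \eqref{zj} and the one-dimensional inequality
$$
\|y\|_{L^\infty(I)}+N^{-1}\|y_r\|_{L^\infty(I)}\lesssim N^{1/2}\bigl(\|y\|_{L^2(I)}+N^{-2}\|\Delta y\|_{L^2(I)}\bigr).
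$$

For $i\geq 2$ we apply $\partial_r^{i-2}$ to \eqref{z eq} and use induction on $i$. By Lemma~\ref{L:U}, the coefficients of $L$ have $m$ bounded derivatives in $r$, and those of order less than $k$ are continuous. This gives the first bound. A jump on the right side has two possible origins. It may come from a lower derivative of $z_j$ or $z_{j-1}$, in which case the inductive hypothesis applies. Otherwise at least $k$ derivatives fall on a coefficient of $L$. This requires $i\geq k+2$ and leaves at most $i-k-2$ derivatives on $z_{j-1}$.
\end{proof}

\begin{lemma}[Localization to the sphere]\label{L:sphere}
There is a real Lipschitz function $c(t)$, with $|c(0)|\sim1$ and $|c'|\lesssim 1$, such that
$$
\pair Sz=\eps\sum_{i=1,2}\lambda_i^{-k-2}\Re\int_{|t|\le t_*}c(t)\bigl(\cos(\lambda_i\rho)\,U\bar z_0\bigr)(t,r_0)\,dt+O\bigl(\eps N^{-2k-5}Z\bigr).
$$
\end{lemma}

\begin{proof}
By \eqref{zj}, the times $|t|>t_*$ contribute $O(\eps N^{-n})$, which is acceptable. For $|t|\le t_*$, put $H=h(\rho)r^{d-1}\Re(U\bar z)$. By Lemma~\ref{L:U}, $H$ is supported in the interior of $I$, and $|\rho_r|\gtrsim1$ on its support. Let $H_l=(\rho_r^{-1}\partial_r)^l(H/\rho_r)$ and let $\Lambda\in\{\pm\lambda_1,\pm\lambda_2\}$. Integrating by parts $m$ times on each side of $r_0$ gives
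\begin{equation}\label{ibp}
\int e^{i\Lambda\rho}H\,dr=e^{i\Lambda\rho(t,r_0)}\sum_{l=0}^{m-1}\frac{[H_l]}{(-i\Lambda)^{l+1}}+\frac1{(-i\Lambda)^m}\int e^{i\Lambda\rho}H_m\,\rho_r\,dr .
\end{equation}

We may write $H_l=\sum_{i\le l}\Re(c_{l,i}\,\partial_r^i\bar z)$. Here $c_{l,i}$ is bounded and involves derivatives of $U$ of order at most $l-i+1$. By Lemma~\ref{L:U}, it has no jump unless $i\le l-k-1$. Together with Lemma~\ref{L:z}, this shows that $[H_l]=0$ for $l\le k$, and that $[H_l]=O(N^{l-k-1}Z)$ in $L^1_t$ otherwise. As $|\Lambda|\sim N^2$, the terms of \eqref{ibp} with $l\geq k+2$ are $O(N^{-2k-5}Z)$ in $L^1_t$. The final integral term is $O(N^{-m}Z)$, which is the same size.

In $H_{k+1}$, the only term with a jump is the one containing $\partial_r^{k+2}\rho$. By \eqref{jump},
$$
[H_{k+1}]=-2\delta\bigl(\rho\,\rho_r^{-k-3}H\bigr)(t,r_0).
$$
By Lemma~\ref{L:z}, replacing $z$ by $z_0$ in this expression costs $O(N^{-1}Z)$ in $L^1_t$. Finally, $(-i\Lambda)^{k+2}=|\Lambda|^{k+2}$ because $4$ divides $k+2$. The claim follows with
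$$
c(t)=-2\delta|S^{d-1}|\,r_0^{d-1}\bigl(h(\rho)\rho\,\rho_r^{-k-3}\bigr)(t,r_0).\qedhere
$$
\end{proof}

\begin{lemma}[The emitted wave]\label{L:lower}
For a suitable choice of $\zeta$ and all large $N$, we have $|\pair Sz|\gtrsim\eps N^{-2k-4}(\kappa N)^{-1}$.
\end{lemma}

\begin{proof}
The error in Lemma~\ref{L:sphere} is negligible, since $N^{-1}Z=o((\kappa N)^{-1})$. By \eqref{z0 tail}, we may restrict the integrals there to $|t|\le C_0/N$.

Let $\check\phi(y)=\int\phi(x)e^{ixy}\,dx$. We use the asymptotic formula
$$
\sqrt y\,J_{\frac{d-2}2}(y)=\sqrt{2/\pi}\,\cos\bigl(y-(d-1)\tfrac\pi4\bigr)+O(y^{-1})
$$
and linearize $t\xi^2$ at $\xi_0$. For $|t|\le C_0/N$ and a fixed $c_0>0$, this yields
$$
z_0(t,r_0)=c_0\zeta e^{-it\xi_0^2}\sum_\pm e^{\pm ix_0}\,\check\phi\bigl(\kappa(\pm r_0-2\xi_0t)\bigr)+O(\kappa^2/N).
$$
The error has integral $O(\kappa^2N^{-2})=o((\kappa N)^{-1})$. The main term consists of two pulses of duration $(\kappa N)^{-1}$ centred at $\pm t_1$, where $t_1=r_0/(2\xi_0)$. We take $C_0$ so large that $2t_1\le C_0/N$.

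Write $t=\pm t_1+y/(\kappa N)$. Then $t^2=t_1^2+O(\langle y\rangle^2\kappa^{-1}N^{-2})$. Since $\partial_t^3\rho$ is bounded, for $\Lambda\in\{\pm\lambda_1,\pm\lambda_2\}$ and $|t|\le C_0/N$ we have
$$
\Lambda\rho(t,r_0)=\theta_\Lambda+\Lambda\rho_t(0,r_0)\,t+O(\langle y\rangle^2\kappa^{-1}),\qquad\theta_\Lambda:=\Lambda\bigl(\rho+\tfrac12t_1^2\rho_{tt}\bigr)(0,r_0).
$$
Note that $\theta_\Lambda$ is the same for both pulses. We may also replace $c(t)U(t,r_0)$ by its value at $t=0$. Since $\check\phi$ is a Schwartz function, up to an error $o((\kappa N)^{-1})$ the integral of $c\,e^{i\Lambda\rho}U\bar z_0$ equals
$$
c_0\bar\zeta\,c(0)U(0,r_0)e^{i\theta_\Lambda}\sum_\pm e^{\mp ix_0}\int_\R e^{i\nu_\Lambda t}\,\overline{\check\phi\bigl(\kappa(\pm r_0-2\xi_0t)\bigr)}\,dt,
$$
where $\nu_\Lambda=\Lambda\rho_t(0,r_0)+\xi_0^2$.

For three of the four values of $\Lambda$ we have $|\nu_\Lambda|\gtrsim N^2\gg\kappa\xi_0$. The last integral then vanishes, because $\phi$ has compact support. For the remaining value, $\nu_\Lambda=0$ and the sum over $\pm$ equals $2\pi\cos(x_0)/(\kappa\xi_0)$. Choose $\zeta$ so that $\bar\zeta U(0,r_0)e^{i\theta_\Lambda}$ is real for this $\Lambda$. The claim now follows from \eqref{cos}, \eqref{bad1}, and Lemma~\ref{L:sphere}.
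\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:key}]
Lemmas~\ref{L:upper} and~\ref{L:lower} give $N^{-2k-21/4}\lesssim N^{-2k-7}$, which is false for large $N$.
\end{proof}

\section{The drifting soliton}\label{S:drift}

In this section we prove Theorem~\ref{T:drift}. We begin by parametrizing the solitons.

Let $Q\ne0$ be a soliton. Then $e^{i\omega t}Q$ is non-radiating, so Proposition~\ref{P:basic} applies. By uniqueness for the radial ODE, $Q(0)\neq0$, and $Q$ is determined up to sign by its \emph{parameters} $(a,\omega)$, where $a=|Q(0)|$.

We must have $\omega\geq0$. Indeed, $v=r^{(d-1)/2}Q$ solves $v''=(\omega+O(r^{-\sigma}))v$ for $r\ge1$. If $\omega<0$, Gronwall's inequality bounds $(v')^2-\omega v^2$ from below, contradicting $Q\in H^1_x$.

Suppose that $(V_n,f_n)\to(V,f)$ and that corresponding solitons $Q_n$ converge weakly in $H^1_x$ to $Q$. By Proposition~\ref{P:basic}, they converge locally uniformly. If $Q\neq0$, then testing the equation shows that the parameters converge and that $Q$ is a soliton. If also $\omega>0$, the identity $\|\nabla Q\|_2^2+\omega\|Q\|_2^2=-\int G(Q)Q$ gives strong convergence in $H^1_x$, so the energies converge.

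It follows that the following subsets of $\X$ are closed, for $A$ a positive integer and $a$ a positive rational.
\begin{itemize}
\item $\mathcal D_0(A,a)$: there is a soliton with parameters $(a,0)$ and $\|Q\|_{H^1_x}\le A$.
\item $\mathcal D(A)$: there is a compact connected set $\Gamma\subset[A^{-1},A]^2$ of diameter at least $A^{-1}$, all of whose points are parameters of solitons with $\|Q\|_{H^1_x}\le A$ and with a common energy.
\end{itemize}
For the second set, one passes to a Hausdorff limit of the sets $\Gamma$.

\begin{proposition}\label{P:drift}
The sets $\mathcal D_0(A,a)$ and $\mathcal D(A)$ have empty interior.
\end{proposition}

\begin{proof}
Suppose otherwise, and take a compactly supported pair $(V,f)$ in the interior. Choose $R$ so that for $r\geq R$ we have $V=0$, and $|Q|^2<\inf\supp f$ for all radial $Q$ with $\|Q\|_{H^1_x}\le A$. We perturb $V$ by elements $W$ of the Fr\'echet space $\mathcal W$ of smooth real radial functions supported in $|x|\le R$.

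Let $\varphi$ be the radial solution of
$$
\Delta\varphi=\bigl(\omega+V+W+f(\varphi^2)\bigr)\varphi,\qquad\varphi(0)=a,\quad\varphi'(0)=0.
$$
Let $K_\omega$ be the positive decaying radial solution of $\Delta K=\omega K$ on $r>0$, normalized by $K_\omega(R)=1$. The parameters of any soliton of norm at most $A$ are a zero of
$$
\Phi(a,\omega;W):=\varphi'(R)-K_\omega'(R)\varphi(R).
$$
This function is smooth in $a$ and $W$, and also in $\omega$ when $\omega>0$. Let
$$
L_+=-\Delta+\omega+V+f(\varphi^2)+2\varphi^2f'(\varphi^2).
$$

We first show that $\partial_W\Phi\neq0$ at $W=0$, for all $a>0$ and $\omega\ge0$. Take $[r_1,r_2]\subset(0,R)$ on which $\varphi\ne0$. Take a smooth $y$ that vanishes for $r\le r_1$, solves $L_+y=0$ for $r\geq r_2$, and has $y(R)=0$ and $y'(R)=1$. In the direction $W=-L_+y/\varphi$, the derivative of $\varphi$ is $y$, so that of $\Phi$ is $1$. In particular $\Phi(a,0;W)\neq0$ for some arbitrarily small $W$. This settles $\mathcal D_0(A,a)$.

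We turn to $\mathcal D(A)$. By compactness, finitely many directions $W$ make $\Phi$ a submersion near $[A^{-1},A]^2\times\{0\}$. By Sard's theorem, after a small change of $V$ we may assume that $\nabla_{a,\omega}\Phi\ne0$ at all zeros near this square. For small $W$, the zeros in the square are then covered by finitely many fixed open rectangles. In each rectangle the zero set is a graph over one side, depending smoothly on $W$.

A set $\Gamma$ as in the definition of $\mathcal D(A)$ must contain the arc of one of these graphs lying over some interval with rational endpoints. For each such arc, the set of $W$ for which it consists of solitons of norm at most $A$ with a common energy is closed. By Baire's theorem in $\mathcal W$, one of these sets has interior. After changing $V$ again, we thus have an arc of solitons along which $E$ is constant, for every small $W$. Along the arc $dE=-\frac\omega2\,dM$, so $M$ is constant too.

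We claim that $\partial_a\Phi\neq0$ at interior points of this arc when $W=0$. Otherwise $d\omega=0$ at such a point, and the derivative $\psi\in H^1_x$ of $Q$ along the arc obeys
$$
L_+\psi=0,\qquad\psi(0)\neq0,\qquad\langle\psi,Q\rangle=0.
$$
On radial functions, $L_+$ is Fredholm with kernel spanned by $\psi$. So there is a radial $y\in H^2_x$ with $L_+y=-Q$, and we may arrange $y(0)=0$. On $[0,R]$ we then have $y=\partial_\omega\varphi$. For $r\geq R$, decay forces $y=Q(R)\partial_\omega K_\omega+y(R)K_\omega$. Differentiating in $r$ at $R$ gives $\partial_\omega\Phi=0$. This contradicts $\nabla_{a,\omega}\Phi\neq0$.

Thus $\omega$ is a local parameter on the arc. Fix $W\in\mathcal W$, and let $Q_{\omega,\tau}$ be the solitons on the arc for the potential $V+\tau W$, with $\tau$ small and $\omega$ in a small interval. The action $\mathcal S(\omega,\tau)=(E+\frac\omega2M)(Q_{\omega,\tau})$ obeys
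$$
\partial_\omega\mathcal S=\tfrac12M(Q_{\omega,\tau}),\qquad\partial_\tau\mathcal S=\tfrac12\int WQ_{\omega,\tau}^2\,dx .
$$
The first identity shows that $\mathcal S$ is affine in $\omega$. Hence so is $\partial_\tau\mathcal S$. Since $W$ is arbitrary, $Q_{\omega,0}^2(r)$ is affine in $\omega$ for each $r<R$. Now $Q_{\omega,0}$ is smooth across $r=R$, and for $r\geq R$ it is a non-zero multiple of the analytic function $K_\omega$. So $Q_{\omega,0}^2(r)$ is affine in $\omega$ for all $r$. This is impossible, because different values of $\omega$ give different rates of exponential decay.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:drift}]
Let $(V,f)$ lie outside all the sets $\mathcal D_0(A,a)$ and $\mathcal D(A)$. By Proposition~\ref{P:drift}, such pairs form a dense $G_\delta$ set.

Recall that in a compact connected metric space with more than one point, every neighbourhood of a point contains a compact connected set with more than one point. Suppose $\Omega$ meets two circles. Applying this fact to $\Omega$ modulo phase, we obtain a nontrivial continuum of non-zero solitons, bounded in $H^1_x$ and with a common energy. Their parameters form a nontrivial continuum $\Gamma\subset(0,\infty)\times[0,\infty)$.

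If $\Gamma\subset\{\omega=0\}$, it contains a point with $a$ rational, so $(V,f)$ lies in some $\mathcal D_0(A,a)$. Otherwise $\Gamma$ has a nontrivial subcontinuum in $(0,\infty)^2$, so $(V,f)$ lies in some $\mathcal D(A)$. Both cases were excluded.
\end{proof}

\end{document}
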